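\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Weyl's inequality and Waring's problem for thin orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bourgain and Kontorovich (2010, 2014) applied the circle method to thin orbits. Their minor arc estimates need a large critical exponent or a large arithmetic subgroup, and concern specially constructed parts of the orbit. We prove Weyl's inequality, with a power saving and for phases of any degree, for the whole orbit ordered by size. It holds for the continued fraction semigroup of every finite alphabet with at least two letters, and for a class of Kleinian groups containing the Apollonian group. As consequences, we solve Waring's problem for the denominators of continued fractions over each such alphabet, and obtain an asymptotic formula for additive correlations of the multiplicities of Apollonian curvatures.
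\end{abstract}

\section{Introduction}

Many sets of integers arise as the values of a linear form on a thin group or semigroup of integral matrices. The best known are the curvatures in an Apollonian circle packing and the denominators of continued fractions with partial quotients in a finite alphabet $\cA$. Bourgain and Kontorovich introduced the circle method into this subject \cite{BK1}. They proved that almost every admissible integer is a curvature \cite{BK3}, and that almost every integer is a denominator if the Cantor set defined by $\cA$ has dimension close to $1$ \cite{BK2}. Huang \cite{Hu} obtained almost every admissible integer in dimension above $5/6$. For recent work on large alphabets see \cite{Zh}, and for traces see \cite{BK4}.

The classical circle method rests on Weyl's inequality: an exponential sum is small unless its frequency is close to a rational number of small denominator. As far as we know, the corresponding inequality for a thin orbit ordered by size has remained open. The estimates in \cite{BK1,BK2,Hu} replace the orbit by all integral vectors after an application of Cauchy's inequality, and this is too wasteful when the dimension is small. The estimates in \cite{BK3} use a sparse family of circles coming from a Fuchsian subgroup, so they do not control the multiplicities of curvatures studied in \cite{FS}. The closest results are those of Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM} and He--de Saxc\'e \cite{HS}, which give inequalities of this type for the distribution of a random walk after a given number of steps. For the lattice $\mathrm{SL}_2(\bZ)$, see also Str\"ombergsson \cite{St}.

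We prove Weyl's inequality for the counting measure, with no lower bound on the dimension in the case of continued fractions or Fuchsian groups. It follows that these continued fraction denominators, however sparse, form an asymptotic additive basis, and so do their $k$-th powers. It also follows that, in additive problems with many variables, the multiplicity of a curvature may be replaced by its periodic approximations. We do not compute the exponent or the number of variables, and we obtain no local-global theorem for a single value.

The main step is a mean value theorem for the group. Its proof follows Vinogradov's iteration (see \cite[\S8.5]{IK}), with translates of a smaller ball in the group in place of short intervals. The use of archimedean Fourier decay to flatten sums of matrices appears in \cite{HS}, and the removal of a small set before estimating an additive energy appears in \cite{BK4}.

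\medskip
\noindent{\bf Notations and the main results.}
Throughout, $\Gam$, $\delta$ and $\lambda$ are of one of the following two kinds.

\begin{itemize}
\item[(I)] $Q$ is an integral quadratic form of signature $(n,1)$ with $n\geq2$, and $\Gam\subset \mathrm{O}_Q(\bZ)$ is a non-elementary geometrically finite group preserving each sheet of $\{Q=-1\}$. Its critical exponent $\delta$ and the largest rank $r_0$ of a cusp ($r_0=0$ if there is none) satisfy
\begin{align}\label{cond}
\min(\delta,\,2\delta-r_0)>n-2.
\end{align}
We put $\lambda(\gam):={}^tu\gam v$ with fixed non-zero $u,v\in\bZ^{n+1}$.
\item[(II)] $\cA$ is a finite set of at least two positive integers, and $\Gam$ is the monoid of products of an even number of matrices $\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$, $a\in\cA$. Here $\delta>0$ is \emph{twice} the Hausdorff dimension of $\{[0;a_1,a_2,\dots]: a_i\in\cA\}$, and $\lambda$ is a non-zero linear form in the entries with non-negative integral coefficients.
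\end{itemize}
The condition \eqref{cond} is automatic for $n=2$. It also holds for lattices, and for the Apollonian group, where $n=3$, $r_0=1$ and $\delta=1.305\ldots$.

Write $e(x):=e^{2\pi ix}$, and let $\|x\|_{\bT}$ be the distance from $x$ to $\bZ$. For a real polynomial $f(x)=\alpha_kx^k+\cdots+\alpha_1x$, put
\begin{align*}
H_N(f):=\min_{q\geq1}\Big(q+\max_{1\leq j\leq k}N^j\|q\alpha_j\|_{\bT}\Big).
\end{align*}
By a polytope we mean a bounded set of real matrices defined by finitely many linear inequalities, strict or not.

\begin{thm}\label{main}
For every $k\geq1$ there is $\eta>0$ such that, for every polytope $\Omega$,
\begin{align*}
\sum_{\gam\in\Gam\cap N\Omega}e\big(f(\lambda(\gam))\big)\ll N^{\delta}H_N(f)^{-\eta}
\end{align*}
uniformly in $N\geq1$ and in the polynomial $f$ of degree at most $k$.
\end{thm}

The trivial bound is $N^{\delta}$. There is no loss of $N^{\eps}$, so the sum is $o(N^{\delta})$ as soon as one $\alpha_j$ is irrational.

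\begin{thm}\label{waring}
In the case {\rm(II)}, let $k\geq1$ and let $d$ be the greatest common divisor of the numbers $\lambda(\gam)^k$, $\gam\in\Gam\setminus\{1\}$. There is $s$ such that every large multiple of $d$ is a sum of at most $s$ of these numbers. In particular, every large integer is a sum of boundedly many $k$-th powers of denominators of continued fractions with partial quotients in $\cA$.
\end{thm}

\begin{thm}\label{apol}
Let $m(t)$ be the number of circles of curvature $t\geq1$ in a bounded primitive integral Apollonian packing, and let $F(a;q)$ be the limiting proportion of circles with curvature $\equiv a\bmod q$. For every sufficiently large $s$ there is $c_s>0$ such that, as $t\to\infty$,
\begin{align*}
\sum_{t_1+\cdots+t_s=t}m(t_1)\cdots m(t_s)\sim c_s\,\mathfrak{S}_s(t)\,t^{s\delta-1},
\end{align*}
where
\begin{align*}
\mathfrak{S}_s(t):=\lim_{l\to\infty}\ l!\sum_{\substack{a_1,\dots,a_s\bmod l!\\ a_1+\cdots+a_s\equiv t}}F(a_1;l!)\cdots F(a_s;l!)\in\Big[\frac12,\frac32\Big].
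\end{align*}
\end{thm}

The letters $c,C$ denote positive constants which may change from line to line. All constants may depend on $\Gam,\lambda,k$, and on $\Omega,\eps,s$ where these occur. For a parameter $D\geq2$, constant factors are absorbed into $D^{O(1)}$.

\section{Norm balls in thin groups}

This section establishes two properties of norm balls: they factor into smaller balls, and slowly varying phases cancel on them.

\subsection{Norms and representations}

In the case (I), fix a point $o$ in the convex hull of the limit set. Take real coordinates in which $Q=-z_0^2+z_1^2+\cdots+z_n^2$ and $o=(1,0,\dots,0)$, and let $\|\cdot\|$ be the Euclidean operator norm in these coordinates. Then $\|\gam\|=e^{d(o,\gam o)}$.

In the case (II), let $\|\cdot\|$ be the usual operator norm. We identify the elements of $\Gam$ with words of even length in $\cA$. The lower right entry $q(\gam)$ is the denominator of the corresponding continued fraction. We have $q(g)q(h)\leq q(gh)\leq2q(g)q(h)$, and every entry of $\gam\neq1$ is $\asymp\|\gam\|$.

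In both cases $\|\gam^{-1}\|=\|\gam\|$. By \cite{Ro} and \cite{He}, the ball $B(R):=\{\gam\in\Gam:\|\gam\|\leq R\}$ satisfies
\begin{align}\label{growth}
\#B(R)\asymp R^{\delta}\qquad(R\geq1).
\end{align}

For $1\leq j\leq k$ we define a column vector $Y_j(z)$ of forms of degree $j$, of length $d_j$. In the case (I), its entries are a $\bZ$-basis of the $Q$-harmonic forms with integral coefficients in the original coordinates. In the case (II), they are the monomials in two variables. For a real matrix $x$, define $\rho_j(x)$ by $Y_j(xz)=\rho_j(x)Y_j(z)$, where in the case (I) the left side is replaced by its harmonic part. The entries of $\rho_j(x)$ are forms of degree $j$ in $x$, and $\rho_j$ restricts to a homomorphism $\Gam\to\mathrm{GL}_{d_j}(\bZ)$.

\begin{lem}\label{power}
For $1\leq i\leq k$ there are $a_i\in\bQ$ and rational matrices $A_{ij}$, with $A_{ii}\neq0$, such that $\lambda(\gam)^i=a_i+\sum_{1\leq j\leq i}\tr(A_{ij}\rho_j(\gam))$ on $\Gam$.
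\end{lem}

\begin{proof}
In the case (I), write $({}^tuz)^i=\sum_l Q(z)^lP_{i-2l}(z)$ with rational harmonic forms $P_j$. Since $Q$ is irreducible, $P_i\neq0$. Put $z=\gam v$. If $P_j={}^t\theta_jY_j$, then $P_j(\gam v)=\tr(Y_j(v)\,{}^t\theta_j\rho_j(\gam))$. Moreover $Y_i(v)\neq0$, because the $i$-th powers of isotropic linear forms are harmonic and do not all vanish at $v$.

In the case (II), the constants and the entries of $\rho_1,\dots,\rho_i$ span the polynomial functions of degree at most $i$ on $\mathrm{SL}_2$ over $\bQ$. We have $A_{ii}\neq0$ because $\lambda(\gam)\asymp\|\gam\|$ for $\gam\neq1$.
\end{proof}

Put $\rho:=(\rho_j)_{j\leq k}$, $\cM:=\bigoplus_j\mathrm{M}_{d_j}(\bR)$ and $\Lambda:=\bigoplus_j\mathrm{M}_{d_j}(\bZ)$. Let $|\cdot|$ denote the largest absolute value of an entry. For $\Theta,X\in\cM$, put
\begin{align*}
\la\Theta,X\ra:=\sum_j\tr(\Theta_jX_j),\qquad |\Theta|_R:=\max_jR^j|\Theta_j|.
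\end{align*}
Let $\cW$ be the set of $1$-Lipschitz complex functions of a real matrix $x$ which are supported in $\|x\|\leq1$. They are bounded by $1$. For $w\in\cW$, put
\begin{align*}
S_R(\Theta,w):=R^{-\delta}\sum_{\gam\in\Gam}w(\gam/R)\,e(\la\Theta,\rho(\gam)\ra).
\end{align*}

\subsection{Factorization of a ball}

\begin{prop}\label{factor}
There is $C$ with the following property. Let $K,L\geq1$, $D\geq2$ and $D_1:=D^C$. There are functions $W_g\geq0$, $g\in B(D_1K)$, supported in $\|y\|\leq D_1L$ and with Lipschitz constant at most $D_1/L$, such that
\begin{align*}
W(\gam):=\sum_{\substack{g\in B(D_1K),\ h\in\Gam\\ gh=\gam}}W_g(h)
\end{align*}
is at most $1$ on $B(KL)$, and equals $1$ there with at most $(KL)^{\delta}/D$ exceptions.
\end{prop}

\begin{proof}
Put $N:=KL$ and $\varphi(x):=\min(1,\max(0,2-\|x\|))$.

\noindent{\bf The case (I).}
We first show that, for a suitable $D_0=D^{O(1)}$, all but $N^{\delta}/D$ elements of $B(N)$ satisfy
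\begin{align}\label{good}
\|\gam\|\geq N/D_0,\qquad \gam\in B(D_0K)B(D_0L).
\end{align}
The first condition is covered by \eqref{growth}. The second is trivial if $\|\gam\|\leq K$. Otherwise let $z$ be the point of $[o,\gam o]$ at distance $\log K$ from $o$. The second condition holds if $d(z,\Gam o)\leq\log D_0$.

Outside an invariant family of disjoint horoballs, which we take to avoid $\Gam o$, the group acts cocompactly on the convex hull. Hence in the remaining case $z$ lies in one of these horoballs. The segment enters and leaves it within $O(1)$ of points $go$ and $gpo$, where $p$ belongs to one of finitely many cusp stabilizers. Thus $\gam=gph$ with
\begin{align*}
\|g\|\|p\|\|h\|\ll N,\qquad K/\|p\|\ll\|g\|\ll K,\qquad \|p\|\gg D_0.
\end{align*}
There are $O(X^{r_0/2})$ elements $p$ with $\|p\|\asymp X$. For each there are $O(\log 2X)$ dyadic ranges of $\|g\|$, and each range gives $O((N/X)^{\delta})$ pairs $(g,h)$. Since $\delta>r_0/2$, the total is $O(D_0^{-c}N^{\delta})$. This proves the claim.

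Next suppose that $\gam=gh=g'h'$ with $\|g\|,\|g'\|\leq D_0K$, $\|h\|,\|h'\|\leq2D_0L$ and $\|\gam\|\geq N/(2D_0)$. Gromov's four point inequality for $o,go,g'o,\gam o$ gives
\begin{align*}
\|g^{-1}g'\|\,\|\gam\|\ll\max(\|g\|\|h'\|,\|g'\|\|h\|).
\end{align*}
Hence $\|g^{-1}g'\|\leq U$ for some $U\ll D_0^3$. For $g\in B(D_0K)$, define
\begin{align*}
r_g(y):=\sum_{\substack{b\in B(U)\\ \|gb\|\leq D_0K}}\varphi\Big(\frac{b^{-1}y}{D_0L}\Big),\qquad
W_g(y):=\varphi\Big(\frac{y}{D_0L}\Big)\frac{1-\varphi(2D_0gy/N)}{\max(1,r_g(y))},
\end{align*}
and put $W_g:=0$ for the other $g$. These functions have Lipschitz constant $D^{O(1)}/L$. If $gh=\gam$ and $W_g(h)\neq0$, then $r_g(h)$ equals
\begin{align*}
r(\gam):=\sum_{g'\in B(D_0K)}\varphi\big(g'^{-1}\gam/(D_0L)\big)
\end{align*}
by the choice of $U$. Therefore $W(\gam)=(1-\varphi(2D_0\gam/N))\min(1,r(\gam))$. This is at most $1$, and equals $1$ under \eqref{good}.

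\noindent{\bf The case (II).}
Put $W_g(y):=\varphi(y/(C'L))$, with a large constant $C'$, if $q(g)\geq K$ and no shorter even prefix of $g$ has this property. Put $W_g:=0$ otherwise. On $B(N)$ we then have $W(\gam)=1$ if $q(\gam)\geq K$, and $W(\gam)=0$ for the other $O(K^{\delta})$ elements. This suffices unless $L\leq D^{O(1)}$. In that case take $W_g(y):=\max(0,1-\|y-1\|)$ for all $g\in B(N)$.
\end{proof}

\subsection{Cancellation at low frequencies}

\begin{lem}\label{sublevel}
Let $\nu,\nu'$ be finite measures on $[-1,1]^l$ which give mass $O(r^{\sigma})$ to every ball of radius $r$, where $\sigma>l-1$. If $p(x,y)$ is a real polynomial of bounded degree whose largest coefficient has absolute value $1$, then $(\nu\times\nu')\{|p|\leq r\}\ll r^c$.
\end{lem}

\begin{proof}
First let $p$ depend only on $x$, and let $r$ be small. At each point some derivative of $p$ is $\gg1$. If $|p(x)|\leq r$, take the least $i\geq1$ such that a derivative of order $i$ at $x$ exceeds $\tau:=r^{1/3^i}$ in absolute value. Then a derivative $p_1$ of order $i-1$ satisfies
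\begin{align}\label{grad}
|p_1(x)|\leq\tau^3,\qquad|\nabla p_1(x)|>\tau.
\end{align}
Within distance $\tau^2$ of such a point, $\nabla p_1\neq0$ and $|p_1|\ll\tau^2|\nabla p_1|$. For a polynomial $p_2\neq0$ in one variable, the set where $|p_2|\ll\tau^2|p_2'|$ has length $O(\tau^2)$, as the partial fraction expansion of $p_2'/p_2$ shows. Applying this on lines parallel to the axes, we see that the $\tau^2$-neighbourhood of the set \eqref{grad} has volume $O(\tau^2)$. So this set is covered by $O(\tau^{2-2l})$ balls of radius $\tau^2$, and its $\nu$-measure is $O(\tau^{2(\sigma-l+1)})$. There are boundedly many choices of $i$ and $p_1$, and the claim follows.

In general, regard $p$ as a polynomial in $x$. By the case just proved, one of its coefficients exceeds $r^{1/2}$ in absolute value for $y$ outside a set of $\nu'$-measure $O(r^{c})$. For such $y$, apply the same case in $x$.
\end{proof}

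\begin{lem}\label{cone}
There is a finite measure $\mu$ on a compact set of non-zero matrices such that, uniformly for $w\in\cW$,
\begin{align}\label{equi}
R^{-\delta}\sum_{\gam\in\Gam}w(\gam/R)=\int\!\!\int_0^{\infty}w(rx)\,r^{\delta-1}dr\,d\mu(x)+O(R^{-c}),
\end{align}
and, uniformly for $j\leq k$ and $|\Theta_j|=1$,
\begin{align}\label{nonconc}
\mu\{x:|\tr(\Theta_j\rho_j(x))|\leq r\}\ll r^c.
\end{align}
In the case {\rm(I)}, the same holds for each coset of a subgroup of finite index.
\end{lem}

\begin{proof}
{\bf The case (I).}
Let $G$ be the identity component of $\mathrm{O}_Q(\bR)$, $\mathsf{K}$ the stabilizer of $o$, $a_t$ the translations along a geodesic through $o$, and $\mathsf{M}$ their centralizer in $\mathsf{K}$. Right multiplication by a fixed element of $\Gam$ preserves both assertions, after a rescaling of $w$. So it suffices to treat a torsion-free subgroup $\Gam_0\subset G$ of finite index in $\Gam$. It is Zariski dense by \eqref{cond}.

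We have $a_t=e^t\pi+O(1)$, where $\pi$ has rank one and is fixed by $\mathsf{M}$ on both sides. Let $\nu$ be the Patterson--Sullivan measure on $S^{n-1}$. By Roblin's theorem \cite{Ro}, the counting measure of the pairs $(\gam o,\gam^{-1}o)$ with $\|\gam\|\leq R$, divided by $R^{\delta}$, converges to a positive multiple of $\nu\times\nu$. Hence \eqref{equi} holds with error $o(1)$, where $\mu$ is a multiple of the image of $\nu\times\nu$ under $(\xi,\xi')\mapsto\frac12{}^t(1,\xi)(1,-\xi')$.

To obtain a rate we use the thickening argument of \cite{EM} and exponential mixing. There are $c>0$ and $l$ such that, for smooth $\mathsf{M}$-invariant $\psi_1,\psi_2$ supported in a fixed compact subset of $\Gam_0\backslash G$ and for $t\geq0$,
\begin{align}\label{mix}
e^{(n-1-\delta)t}\!\int_{\Gam_0\backslash G}\!\psi_1(xa_t)\psi_2(x)dx=m_+(\psi_1)m_-(\psi_2)+O(e^{-ct}\|\psi_1\|_{C^l}\|\psi_2\|_{C^l}),
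\end{align}
where $m_{\pm}$ are the normalized Burger--Roblin measures. This is proved in \cite{MO} for $\delta>\max(n-2,\frac{n-1}2)$, and in \cite{SW} for convex cocompact groups. These two cases cover \eqref{cond}.

Let $\psi$ be a smooth probability density on the $\eps$-neighbourhood of $1$ in $G$ with $\|\psi\|_{C^l}\ll\eps^{-C}$, and put $\Psi(x):=\sum_{\gam\in\Gam_0}\psi(\gam x)$. In this paragraph the constants do not depend on $\eps$. Unfolding gives
\begin{align*}
\sum_{\gam\in\Gam_0}\iint w(x^{-1}\gam y/R)\psi(x)\psi(y)\,dx\,dy=\int_Gw(g/R)\int_{\Gam_0\backslash G}\Psi(xg)\Psi(x)\,dx\,dg.
\end{align*}
The left side is $\sum w(\gam/R)+O(\eps R^{\delta})$. On the right, write $g=\kappa a_t\kappa'$ with $\kappa,\kappa'\in\mathsf{K}$; the Haar density is a multiple of $\sinh^{n-1}t$. Replacing $w(g/R)$ by $w(e^t\kappa\pi\kappa'/R)$ costs $O(R^{\delta-1})$. We may then average $\kappa$ and $\kappa'$ over $\mathsf{M}$ and apply \eqref{mix}. After the substitution $r=e^t/R$, we obtain
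\begin{align*}
R^{-\delta}\sum_{\gam\in\Gam_0} w(\gam/R)=I_{\eps}(w)+O(\eps+\eps^{-C}R^{-c}),
\end{align*}
with $I_{\eps}(w)$ independent of $R$. Letting $R\to\infty$ shows that $I_{\eps}(w)$ is within $O(\eps)$ of the main term in \eqref{equi}. Taking $\eps$ to be a small negative power of $R$ proves \eqref{equi}.

The matrix $\rho_j(\pi)$ is the projection onto the highest weight line of the irreducible representation $\rho_j$ of $G$. The $\mathsf{K}$-orbit of this line equals its $G$-orbit, so it spans the representation. The same holds in the dual. Hence the matrices $\rho_j(\kappa\pi\kappa')=\rho_j(\kappa)\rho_j(\pi)\rho_j(\kappa')$ span $\mathrm{M}_{d_j}(\bR)$. Thus the linear map sending $\Theta_j$ to the polynomial $\tr(\Theta_j\rho_j(x))$ on $S^{n-1}\times S^{n-1}$ is injective. By the global measure formula \cite{SV}, a ball of radius $r$ has $\nu$-measure $O(r^{\min(\delta,2\delta-r_0)})$. Now \eqref{nonconc} follows from \eqref{cond} and Lemma \ref{sublevel}, applied in stereographic charts after clearing denominators.

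\noindent{\bf The case (II).}
Let $\cL_z\phi(x):=\sum_{a\in\cA}(a+x)^{-z}\phi(1/(a+x))$ act on the $C^1$ functions on $[(1+\max\cA)^{-1},1]$. By \cite{Na,MOW}, the operator $(1-\cL_z^2)^{-1}$ is holomorphic in a half plane $\Re z>\delta-c$ except for a simple pole at $z=\delta$, and grows at most polynomially in $|\Im z|$. For $g,h\in\Gam\setminus\{1\}$, put $J_g(x):=g_{21}x+g_{22}$. Then
\begin{align*}
\sum_{\gam\in\Gam}q(g\gam h)^{-z}=q(h)^{-z}\big((1-\cL_z^2)^{-1}J_g^{-z}\big)(h_{12}/h_{22}),
\end{align*}
and $\|J_g^{-z}\|_{C^1}\ll1+|z|$. Mellin inversion with smooth upper and lower cutoffs gives
\begin{align}\label{renewal}
\#\{\gam:q(g\gam h)\leq X\}=b(g,h)X^{\delta}+O(X^{\delta-c})
\end{align}
uniformly in $g,h$. By \eqref{growth}, $b(g,h)\ll(q(g)q(h))^{-\delta}$.

The numbers $b(g,h)$ are additive when $g$ is extended to the right or $h$ to the left. So there is a measure $\mu_0$ on pairs $(x,y)$ of points of the Cantor set which gives mass $\delta\, b(g,h)$ to the pairs where the expansion of $x$ begins with $g$ and that of $y$ with the reverse of $h$. On this set, $g\gam h/q(g\gam h)={}^t(x,1)(y,1)+O(2^{-l})$ if $g$ and $h$ have length $l$. Let $\mu$ be the image of $\mu_0$ under $(x,y)\mapsto{}^t(x,1)(y,1)$. Take $l$ even and close to a small multiple of $\log R$, apply partial summation to \eqref{renewal}, and sum over $g,h$. This gives \eqref{equi}, since there are only $O((\#\cA)^{2l})$ words of length below $2l$.

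Finally $\mu_0\leq C\,\nu\times\nu$, where $\nu$ is the Hausdorff measure on the Cantor set, and $\nu$ gives mass $O(r^{\delta/2})$ to an interval of length $r$. The coefficients of $\tr(\Theta_j\rho_j({}^t(x,1)(y,1)))$ are the entries of $\Theta_j$ multiplied by binomial coefficients. So Lemma \ref{sublevel} gives \eqref{nonconc}.
\end{proof}

\begin{prop}\label{low}
There is $0<c_0<1$ such that $S_R(\Theta,w)\ll|\Theta|_R^{-c_0}$ whenever $w\in\cW$ and $1\leq|\Theta|_R\leq R^{c_0}$.
\end{prop}

\begin{proof}
Put $T:=|\Theta|_R$ and $P(x):=\sum_jR^j\tr(\Theta_j\rho_j(x))$, so that $\la\Theta,\rho(\gam)\ra=P(\gam/R)$. The function $w\,e(P)$ has Lipschitz constant $O(T)$. By \eqref{equi},
\begin{align*}
S_R(\Theta,w)=\int\!\!\int_0^{C}w(rx)e(P(rx))\,r^{\delta-1}dr\,d\mu(x)+O(TR^{-c}).
\end{align*}
By \eqref{nonconc}, for $x$ outside a set of measure $O(T^{-c})$, the polynomial $r\mapsto P(rx)$ has a coefficient of absolute value at least $T^{1/2}$. It has no constant term. For such $x$, van der Corput's lemma bounds the integral of $e(P(rx))$ over any subinterval of $[0,C]$ by $O(T^{-1/(2k)})$. We estimate the range $r\leq T^{-1/(4k)}$ trivially and integrate by parts on the rest.
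\end{proof}

We fix this $c_0$, and an integer $m$ with $2mc_0>\dim\cM$. In a sum $\sum\pm$, the first half of the signs are $+$ and the others are $-$.

\begin{lem}\label{flat}
Let $R\geq1$ and $R^{-c_0/2}\leq r\leq1$.
\begin{itemize}
\item[\rm(i)] If $|\Theta|_R=1$, then $\la\Theta,\rho(\gam)\ra$ lies in a given interval of length $r$ for $O(r^{c_0}R^{\delta})$ elements $\gam\in B(R)$.
\item[\rm(ii)] The point $\big(R^{-j}\sum_{i\leq2m}\pm\rho_j(\gam_i)\big)_j$ lies in a given ball of radius $r$ in $\cM$ for $O(r^{\dim\cM}R^{2m\delta})$ tuples in $B(R)^{2m}$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $R$ is large. The weight $\max(0,1-\|\gam\|/(2R))$ is at least $1/2$ on $B(R)$. Majorize the interval or the ball by a product of Fej\'er kernels with Fourier support in $|\xi|\leq1/r$, and apply Proposition \ref{low} at the scale $2R$. The two numbers are bounded by constant multiples of
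\begin{align*}
R^{\delta}r\int_{|\xi|\leq1/r}\min(1,|\xi|^{-c_0})\,d\xi,\qquad R^{2m\delta}r^{\dim\cM}\int_{\cM}\min(1,|\xi|^{-2mc_0})\,d\xi,
\end{align*}
respectively.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The inequality for matrix coefficients}

For $\Theta\in\cM$, put
\begin{align*}
H_R(\Theta):=\min_{q\geq1,\ Z\in\Lambda}\big(q+|q\Theta-Z|_R\big).
\end{align*}
This is non-decreasing in $R$ and at most $2R^k$. We prove the following stronger form of Theorem \ref{main}.

\begin{thm}\label{matrix}
There is $\eta_0>0$ such that $S_N(\Theta,w)\ll H_N(\Theta)^{-\eta_0}$ for all $N\geq1$, $\Theta\in\cM$ and $w\in\cW$.
\end{thm}

\begin{proof}[Deduction of Theorem \ref{main}]
We may assume that $N$ is large. Choose $A\geq1$ with $\|x\|\leq A/2$ on $\Omega$, and put $R:=AN$. By Lemma \ref{power}, $f(\lambda(\gam))$ differs by a constant from $\la\Theta,\rho(\gam)\ra$, where $\Theta_j:=\sum_{i\geq j}\alpha_iA_{ij}$. Let $q$ attain $H:=H_R(\Theta)$. Since $A_{jj}\neq0$, descending induction on $j$ gives a fixed integer $b\geq1$ with $\|bq\alpha_j\|_{\bT}\ll HR^{-j}$ for all $j$. Hence $H_N(f)\ll H$.

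Replace the indicator of $\Omega/A$ by $\max(0,1-r^{-1}\mathrm{dist}(x,\Omega/A))$, where $R^{-c_0/2}\leq r\leq1/2$. The two functions differ only within distance $r$ of finitely many hyperplanes. Since $\rho_1$ is conjugate to the standard representation, Lemma \ref{flat}(i) applies to these hyperplanes. Thus the sum in Theorem \ref{main} is $O(N^{\delta}(r^{-1}H^{-\eta_0}+r^{c_0}))$. Take $r=H^{-c}/2$ with $c$ small.
\end{proof}

\subsection{A mean value theorem}

Put $V:=\sum_jjd_j^2$, so that the box $|X_j|\leq R^j$ contains $\asymp R^V$ points of $\Lambda$. For a finite set $\mathcal{G}\subset\Gam$, let $E_s(\mathcal{G})$ be the number of solutions of $\sum_{i\leq2s}\pm\rho(\gam_i)=0$ in $\mathcal{G}$. By Cauchy's inequality, the equation with any other right side has at most $E_s(\mathcal{G})$ solutions.

\begin{prop}\label{mean}
For every $\eps>0$ there are $s$ and $C$ with the following property. For all $R\geq1$ and $D\geq2$ there is $\mathcal{G}\subset B(R)$ such that
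\begin{align*}
\#(B(R)\setminus\mathcal{G})\leq R^{\delta}/D,\qquad E_s(\mathcal{G})\leq D^CR^{2s\delta-V+\eps}.
\end{align*}
\end{prop}

\begin{proof}
The assertion is trivial for $\eps=V$ and $s=1$. Put $\theta:=c_0/(8k)$. It is enough to show that the assertion for $(\eps,s)$ implies the assertion for $((1-\theta)\eps,s+m)$.

Put $K:=R^{\theta}$ and $L:=R^{1-\theta}$. By Proposition \ref{factor}, all but $R^{\delta}/(2D)$ elements of $B(R)$ lie in $B(D_1K)B(D_1L)$, where $D_1=D^{O(1)}$. If $R\leq D^{O(1)}$, we can take $\mathcal{G}=B(R)$. So we assume that $R$ is large and $D_1\leq K$.

Apply the hypothesis to $B(D_1L)$, with a large fixed power of $D$ in place of $D$. We obtain $\mathcal{G}'\subset B(D_1L)$ such that
\begin{align*}
E_s(\mathcal{G}')\leq D^{O(1)}L^{2s\delta-V+\eps},
\end{align*}
and such that $\mathcal{G}:=B(R)\cap B(D_1K)\mathcal{G}'$ omits at most $R^{\delta}/D$ elements of $B(R)$. Put
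\begin{align*}
\Phi(\Theta):=\sum_{\gam\in B(R)}e(\la\Theta,\rho(\gam)\ra),\qquad \Phi_g(\Theta):=\sum_{h\in\mathcal{G}'}e(\la\Theta,\rho(gh)\ra).
\end{align*}
Counting solutions and then using H\"older's inequality, we get
\begin{align}\label{holder}
E_{s+m}(\mathcal{G})\leq\int_{\cM/\Lambda}|\Phi|^{2m}\Big|\sum_{g\in B(D_1K)}\Phi_g\Big|^{2s}
\leq D^{O(1)}K^{2s\delta}\max_g\int_{\cM/\Lambda}|\Phi|^{2m}|\Phi_g|^{2s}.
\end{align}
The last integral counts the solutions of
\begin{align*}
\sum_{i\leq2m}\pm\rho(\gam_i)=\rho(g)\sum_{i\leq2s}\pm\rho(h_i),\qquad\gam_i\in B(R),\quad h_i\in\mathcal{G}'.
\end{align*}
For given $\gam_i$ there are at most $E_s(\mathcal{G}')$ choices of the $h_i$. There are none unless the point in Lemma \ref{flat}(ii) lies in
\begin{align*}
\Pi:=\rho(g)\{X\in\cM:|X_j|\leq C(D_1/K)^j\ \text{for all }j\},
\end{align*}
where $C\geq1$ depends on $s$.

Since $\det\rho_j(g)=\pm1$, the volume of $\Pi$ is at most $D^{O(1)}K^{-V}$. Since $|\rho_j(g)^{-1}|\ll K^{2j}$, the convex set $\Pi$ contains a ball about $0$ of radius $\gg K^{-3k}$, hence one of radius $r:=R^{-c_0/2}=K^{-4k}$. So $\Pi$ is covered by $O(r^{-\dim\cM}\operatorname{vol}\Pi)$ balls of radius $r$. By Lemma \ref{flat}(ii), there are at most $D^{O(1)}K^{-V}R^{2m\delta}$ choices of the $\gam_i$. Now \eqref{holder} gives
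\begin{align*}
E_{s+m}(\mathcal{G})\leq D^{O(1)}K^{2s\delta-V}R^{2m\delta}L^{2s\delta-V+\eps}=D^{O(1)}R^{2(s+m)\delta-V+(1-\theta)\eps},
\end{align*}
as required.
\end{proof}

\subsection{Bilinear sums}

We use Vinogradov's lemma in the following form \cite[Lemma 3.2]{GT}. Let $0<\kappa<1/2$ and $\tau\leq\kappa/2$. If $\alpha x\bmod1$ lies in an interval of length $\tau$ for at least $\kappa M$ out of $M$ consecutive integers $x$, then $\|q\alpha\|_{\bT}\ll\kappa^{-O(1)}\tau/M$ for some $1\leq q\ll\kappa^{-O(1)}$. The constants are absolute.

\begin{prop}\label{bilinear}
Let $\eps>0$, $R\geq1$, $D\geq2$ and $U\subset B(R)$. If
\begin{align*}
\sum_{g\in B(R)}\Big|\sum_{h\in U}e(\la\Theta,\rho(gh)\ra)\Big|\geq R^{2\delta}/D,
\end{align*}
then $H_{R^2}(\Theta)\leq D^{O(1)}R^{\eps}$.
\end{prop}

\begin{proof}
Take $s$ and $\mathcal{G}$ from Proposition \ref{mean}, for a small $\eps'$ and a large fixed power of $D$. Then
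\begin{align*}
T:=R^{-2\delta}\sum_{g\in\mathcal{G}}\Big|\sum_{h\in U\cap\mathcal{G}}e(\la\Theta,\rho(gh)\ra)\Big|\geq\frac1{2D}.
\end{align*}
Let $R^{2s\delta}\beta(X)$ be the number of solutions of $\sum_{i\leq2s}\pm\rho(\gam_i)=X$ in $\mathcal{G}$. The function $\beta$ has total mass $O(1)$ and is supported in a box $\mathcal{B}:=\{X\in\Lambda:|X_j|\leq CR^j\}$. It is at most $\Delta R^{-V}$, where $\Delta=D^{O(1)}R^{\eps'}$. Put $\phi(Y):=R^{-\delta}\sum_{g\in\mathcal{G}}e(\la\Theta,\rho(g)Y\ra)$. H\"older's inequality in $g$ gives $T^{2s}\ll\sum_Y\beta(Y)|\phi(Y)|$. A second application gives
\begin{align*}
T^{4s^2}\ll\Delta R^{-V}\sum_{Y\in\mathcal{B}}|\phi(Y)|^{2s}\leq\Delta^2R^{-2V}\sum_{X\in\mathcal{B}}\Big|\sum_{Y\in\mathcal{B}}e(\la\Theta,XY\ra)\Big|.
\end{align*}
Thus, for some $\kappa=D^{-O(1)}R^{-2\eps'}<1/2$, the inner sum has absolute value at least $\kappa\#\mathcal{B}$ for at least $\kappa\#\mathcal{B}$ values of $X$. It is a product of geometric sums. So for these $X$, every entry of $\Theta_jX_j$ is within $O(\kappa^{-1}R^{-j})$ of an integer.

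Let $\alpha$ be the $(a,b)$ entry of $\Theta_j$. It is the coefficient of the $(b,1)$ entry of $X_j$ in the $(a,1)$ entry of $\Theta_jX_j$. Fix all other entries of $X$ by the pigeonhole principle, and apply Vinogradov's lemma. We get $q\ll\kappa^{-O(1)}$ with $\|q\alpha\|_{\bT}\ll\kappa^{-O(1)}R^{-2j}$. If the interval is too long for the lemma, then $R^j\ll\kappa^{-2}$ and this holds with $q=1$.

Multiplying the integers $q$ for all entries, we find $H_{R^2}(\Theta)\ll\kappa^{-C_1}$, where $C_1$ depends only on $\dim\cM$. It remains to take $\eps'=\eps/(2C_1)$.
\end{proof}

\begin{lem}\label{split}
Let $N=KL$ with $K,L\geq1$, and suppose that $|S_N(\Theta,w)|\geq1/D$ with $w\in\cW$ and $D\geq2$. There are $D_1=D^{O(1)}$ and at least $D^{-O(1)}K^{\delta}$ elements $g\in B(D_1K)$ such that
\begin{align*}
|S_{D_1L}(\Theta\rho(g),w_g)|\geq D^{-O(1)}\quad\text{for some }w_g\in\cW.
\end{align*}
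\end{lem}

\begin{proof}
Apply Proposition \ref{factor} with $2D$ in place of $D$. Inserting $W(\gam)$ changes $S_N(\Theta,w)$ by at most $1/(2D)$. Hence
\begin{align*}
\sum_{g\in B(D_1K)}\Big|\sum_{h\in\Gam}W_g(h)w(gh/N)e(\la\Theta\rho(g),\rho(h)\ra)\Big|\geq\frac{N^{\delta}}{2D}.
\end{align*}
The function $x\mapsto W_g(D_1Lx)w(D_1gx/K)$ is $D^{O(1)}$ times an element of $\cW$. Each inner sum is at most $D^{O(1)}L^{\delta}$, and there are at most $D^{O(1)}K^{\delta}$ of them. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{matrix}}

Suppose that $|S_N(\Theta,w)|\geq1/D$ with $D\geq2$, and put $H:=H_N(\Theta)$. We have to show that $H\leq D^{O(1)}$. Fix $\eps:=c_0/20$.

First apply Lemma \ref{split} with $K=L=N^{1/2}$, and put $R:=D_1N^{1/2}$. Cut the unit ball into $D^{O(1)}$ cells whose diameter is a sufficiently large negative power of $D$, and replace each $w_g$ by a constant on each cell. For one of the cells, the set $U$ of those $h\in B(R)$ for which $h/R$ lies in the cell satisfies the hypothesis of Proposition \ref{bilinear}, with $D^{O(1)}$ in place of $D$. This proves, for all $N,\Theta,w$ and $D$,
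\begin{align}\label{lossy}
|S_N(\Theta,w)|\geq1/D\quad\Longrightarrow\quad H_N(\Theta)\leq D^{O(1)}N^{\eps}.
\end{align}

We remove the factor $N^{\eps}$ by using \eqref{lossy} again at a smaller scale. Assume that $H\geq D^{C_2}$ with $C_2$ large. Then $H\leq N^{2\eps}$ by \eqref{lossy}. Apply Lemma \ref{split} with $L:=H^3$ and $K:=N/L\geq N^{1/2}$, and apply \eqref{lossy} to each sum it provides. We obtain at least $D^{-O(1)}K^{\delta}$ elements $g\in B(D_1K)$ with
\begin{align}\label{many}
H_L(\Theta\rho(g))\leq D^{O(1)}H^{3\eps}\leq H^{1/2}.
\end{align}

Write $q\Theta=Z+E$ with $Z\in\Lambda$ and $q+|E|_N=H$. By minimality, $q$ and the entries of $Z$ have no common factor. For $g$ as in \eqref{many}, write $q'\Theta\rho(g)=Z'+E'$ with $Z'\in\Lambda$ and $q'+|E'|_L\leq H^{1/2}$. Then
\begin{align*}
q'Z\rho(g)-qZ'=qE'-q'E\rho(g).
\end{align*}
The left side is integral, and the entries of the right side are at most $D^{O(1)}H^{3/2}/L<1$ in absolute value. So both sides vanish. As $\rho(g)$ is invertible over $\bZ$, it follows that $q\mid q'$. Therefore
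\begin{align*}
q\leq H^{1/2},\qquad |E|_N\geq H/2,\qquad|E\rho(g)|_L\leq H^{1/2}.
\end{align*}

Choose $j$ with $N^j|E_j|\geq H/2$. All the elements $g$ in \eqref{many} satisfy
\begin{align*}
|E_j\rho_j(g)|\leq2H^{-1/2}K^j|E_j|.
\end{align*}
Consider an entry of $E_j\rho_j(g)$ in a row where $E_j$ has its largest entry. After division by $(D_1K)^j|E_j|$, it has the form $\la\Theta',\rho(g)\ra$ with $|\Theta'|_{D_1K}=1$. Since $H^{-1/2}\geq N^{-\eps}\geq K^{-c_0/2}$, Lemma \ref{flat}(i) shows that the number of these $g$ is $O(H^{-c_0/2}(D_1K)^{\delta})$. For large $C_2$ this contradicts the lower bound $D^{-O(1)}K^{\delta}$. \qed

\section{Applications}

We now deduce Theorems \ref{waring} and \ref{apol}. We take $\eta\leq\delta/k$, so that boundedly many terms may be added to or removed from the sum in Theorem \ref{main}. For $X\geq1$ we have
\begin{align}\label{measure}
\operatorname{meas}\{\alpha\in[0,1]:H_N(\alpha x^k)\leq X\}\ll X^2N^{-k}.
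\end{align}

\subsection{The case of continued fractions}

Let $S(\alpha)$ be the sum of $e(\alpha\lambda(\gam)^k)$ over $\gam\neq1$ with $\lambda(\gam)\leq N$. Since $\lambda(\gam)\asymp\|\gam\|$, Theorem \ref{main} applies to it, and $S(0)\asymp N^{\delta}$ for large $N$. If $s\eta>1$, a dyadic decomposition and \eqref{measure} give
\begin{align*}
\int_0^1|S(\alpha)|^{2s}d\alpha\ll N^{2s\delta-k}.
\end{align*}
By Cauchy's inequality, $\gg N^k$ integers up to $sN^k$ are sums of $s$ numbers $\lambda(\gam)^k$.

Hence the set $\mathcal{P}$ of sums of at most $s$ numbers $\lambda(\gam)^k/d$ has positive lower density. Its greatest common divisor is $1$. By Schnirelmann's theorem applied to $\mathcal{P}\cup\{0,1\}$, there is $s'$ such that every positive integer is a sum of at most $s'$ elements of $\mathcal{P}$ and an integer $0\leq i\leq s'$. Choose $M$ such that $M,M+1,\dots,M+s'$ are all sums of elements of $\mathcal{P}$. Representing $t-M$ in the first way and $M+i$ in the second, we write every $t>M$ as a sum of boundedly many elements of $\mathcal{P}$.

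For the denominator $\lambda(\gam)=q(\gam)$ we have $d=1$, since a power of any $\gam$ is congruent to the identity modulo a given prime. This proves Theorem \ref{waring}. \qed

\subsection{The case of Apollonian packings}

We recall some facts from \cite{GLMWY,KO}. Let $Q(z)=2\sum z_i^2-(\sum z_i)^2$ be the Descartes form. The Apollonian group $\Gam$ is the free product of the four reflections $R_i$ which replace $z_i$ by $2\sum_{j\neq i}z_j-z_i$, and it is of the kind (I). Let $v$ be the root quadruple of the packing. The circles other than the four root circles correspond bijectively to the elements $\gam\neq1$. If the reduced word of $\gam$ begins with $R_i$, the curvature of its circle is the $i$-th entry of $\gam v$, and this is a largest entry. Since the packing is bounded, the isotropic vector $v$ represents a point outside the limit set, so $\max(\gam v)\asymp\|\gam\|$.

We cut the set of bounded matrices $x$ with $\max(xv)\leq1$ into four polytopes according to the position of the largest entry. Theorem \ref{main} then gives
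\begin{align}\label{apolweyl}
\sum_{t\leq N}m(t)e(f(t))\ll N^{\delta}H_N(f)^{-\eta}.
\end{align}
Apply Lemma \ref{cone} to the cosets of the kernel of reduction modulo $q$. The boundaries of the polytopes are negligible by Lemma \ref{flat}(i). So there is $\kappa>0$ such that, for fixed $a$ and $q$,
\begin{align*}
\sum_{t\leq N,\ t\equiv a\bmod q}m(t)=(\kappa F(a;q)+o(1))N^{\delta}.
\end{align*}
Put
\begin{align*}
S(\alpha):=\sum_{t\leq N}m(t)e(\alpha t),\qquad \widehat F(a/q):=\sum_{b\bmod q}F(b;q)e(ab/q),
\end{align*}
and $I(\beta):=\delta\int_0^1e(\beta x)x^{\delta-1}dx\ll(1+|\beta|)^{-1}$. By partial summation,
\begin{align}\label{major}
S(a/q+\beta/N)=\kappa N^{\delta}\big(\widehat F(a/q)I(\beta)+o(1)\big)
\end{align}
uniformly for bounded $q$ and $\beta$. Comparing \eqref{major} at $\beta=0$ with \eqref{apolweyl}, we get $\widehat F(a/q)\ll q^{-\eta}$ for $(a,q)=1$.

Let $s\eta>2$ and $N=t$. The sum in Theorem \ref{apol} equals $\int_0^1S(\alpha)^se(-t\alpha)d\alpha$. We use \eqref{major} on the arcs with $q\leq X$ and $|\beta|\leq X$. By \eqref{measure} and \eqref{apolweyl}, their complement contributes $O(t^{s\delta-1}X^{2-s\eta})$. Letting first $t$ and then $X$ tend to infinity, we find that the sum is
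\begin{align*}
c_s\,t^{s\delta-1}\Big(\sum_{r\in\bQ/\bZ}\widehat F(r)^se(-tr)+o(1)\Big),\qquad c_s:=\kappa^s\int_{\bR}I(\beta)^se(-\beta)\,d\beta.
\end{align*}
The integral is the value at $1$ of the $s$-fold convolution of the density $\delta x^{\delta-1}$ on $[0,1]$, so $c_s>0$. The series converges absolutely. By orthogonality, its part with $l!\,r=0$ is the $l$-th term in the limit defining $\mathfrak{S}_s(t)$. Hence the series equals $\mathfrak{S}_s(t)$.

It remains to show that $\sum_{r\neq0}|\widehat F(r)|^s\leq1/2$ for large $s$. By dominated convergence, it suffices to check that $|\widehat F(r)|<1$ for $r\neq0$. If this fails, there are a prime $p$ and a class $a$ such that all but $o(N^{\delta})$ circles of curvature $O(N)$ have curvature $\equiv a\bmod p$.

Let $\gam\in B(N)$ begin with $R_i$, and let $j,j',j''$ be the other indices. The entries of $R_{j''}R_{j'}R_j\gam v$ are the curvatures of the circles of $\gam$, $R_j\gam$, $R_{j'}R_j\gam$ and $R_{j''}R_{j'}R_j\gam$. They are $O(N)$, and each circle arises from boundedly many $\gam$. So some primitive solution of $Q(z)=0$ has all its entries $\equiv a\bmod p$. For odd $p$ this gives $8a^2\equiv0$, contrary to primitivity. For $p=2$ all entries must be odd, and then $2\sum z_i^2\equiv8\bmod16$ is not a square. This proves Theorem \ref{apol}. \qed

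\end{document}
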